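# Local limit theorems for subgraph counts in sparse random graphs and the random-connection model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gilmer and Kopparty conjectured that the number of copies of a connected graph $H$ in $G(n,p)$ satisfies a local central limit theorem whenever it satisfies a central limit theorem. We show that this is false for every unbalanced $H$ and for some strictly balanced $H$. We identify an obstruction, a gap in an explicit finite list of exponents. For every connected $H$ we prove the local limit theorem whenever there is no gap, both in $G(n,p)$ and in the Poisson random-connection model with a smooth positive kernel. The criterion is exact for a large class of graphs, including all graphs on at most eight vertices. As a corollary, the conjecture holds throughout $p\le1/2$ for trees and for all connected vertex- or edge-transitive graphs.

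## 1. Introduction

Fix a connected graph $H$ with $h$ vertices and $d\ge1$ edges, and let $p=p(n)\le 1/2$. Let $X$ count the copies of $H$ in one of two models.

* The Erdős–Rényi graph $G(n,p)$.
* The random-connection model (RCM). Its vertices form a Poisson process of intensity $n$ on a closed unit cube of any fixed dimension. Points $x,y$ are joined independently with probability $pW(x,y)$, where $W$ is a fixed symmetric $C^\infty$ function with values in $(0,1]$. An example is the Rayleigh kernel $e^{-\beta|x-y|^2}$.

Write $\mu=\mathbb EX$, $\sigma^2=\operatorname{Var}X$ and
$$\mathrm{Err}=\sup_{k\in\mathbb Z}\Big|\sigma\,\mathbb P(X=k)-\tfrac1{\sqrt{2\pi}}e^{-(k-\mu)^2/2\sigma^2}\Big|.$$
The *local central limit theorem* (LCLT) is the statement $\mathrm{Err}\to0$.

Unless stated otherwise, subgraphs have at least one edge and no isolated vertices. Put
$$\Psi_F=n^{v(F)}p^{e(F)},\qquad \Phi=\min_{F\subseteq H}\Psi_F,\qquad m(H)=\max_{F\subseteq H}\frac{e(F)}{v(F)}.$$
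The graph $H$ is *balanced* if it attains this maximum, and *strictly balanced* if no proper subgraph does.

### Previous results

In $G(n,p)$, Ruciński [Ru] proved that $X$ is asymptotically normal exactly when $p\gg n^{-1/m(H)}$. Barbour, Karoński and Ruciński [BKR] gave the rate $\Phi^{-1/2}$ for Lipschitz test functions. Gilmer and Kopparty [GK] proved the LCLT for triangles at constant $p$. They conjectured it for every connected $H$ in the whole range of asymptotic normality. The following cases were known:

* constant $p$, for cliques by Berkowitz [Be], and for all connected $H$ by Sah and Sawhney [SS], with error $n^{-1/2+o(1)}$;
* triangles in sparse graphs, by Röllin and Ross [RR] and Araújo and Mattos [AM];
* cliques for $n^{-1/m(H)}\ll p\le1/2$, by Cohen Antonir, Hoshen and Zhukovskii [CHZ].

In the RCM, Liu and Privault [LP1] proved normal approximation in Kolmogorov distance for $p\gg n^{-1/\zeta}$, where $\zeta=\max_F e(F)/(v(F)-1)$. Their kernels are more general than ours. See [LP2, CCCB] for further limit theorems in this and related models, and [PP] for local limit theorems in random geometric graphs. I know of no earlier LCLT for the RCM considered here.

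### New results

For $0\le\alpha<1/m(H)$ let $\psi(F)=v(F)-\alpha e(F)$, which is positive. Call $F\subseteq H$ *closed* if $\psi(F')\ge\psi(F)$ whenever $F\subseteq F'\subseteq H$. Let
$$\psi_1<\dots<\psi_r$$
be the values of $\psi$ on closed connected subgraphs. Thus $\psi_1=\min\psi$ and $\psi_r=\psi(H)$. We say that **$(H,\alpha)$ has a gap** if $\psi_{j+1}\ge2\psi_j$ for some $j$.

Informally, the copies of a closed $F$ move $X$ in steps of size $\Psi_H/\Psi_F$, over a range $\Psi_H/\Psi_F^{1/2}$. At a gap, the finer fluctuations cannot fill the space between the coarser steps.

**Theorem 1.** Let $H$ be connected and $p=n^{-\alpha+o(1)}\le1/2$, with $0\le\alpha<1/m(H)$. Suppose $(H,\alpha)$ has no gap.

(a) In $G(n,p)$, $\mathrm{Err}\le\Phi^{-1/2}n^{o(1)}$.

(b) In the RCM, if $\alpha>0$, then $\mathrm{Err}\le\min(\Phi,n)^{-1/2}n^{o(1)}$.

**Theorem 2.** Consider $G(n,p)$ and connected $H$.

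(a) If $H$ is unbalanced, there is $c>0$ such that the LCLT fails whenever $n^{-1/m(H)}\ll p\le n^{-1/m(H)+c}$.

(b) Suppose $H$ does not contain two vertex-disjoint, non-adjacent connected subgraphs that each have more edges than vertices. (This is automatic if $h\le8$.) For $p=n^{-\alpha}$ with $0<\alpha<1/m(H)$, the LCLT holds if and only if $(H,\alpha)$ has no gap.

(c) There is a strictly balanced $H$ for which, as $p$ increases, the LCLT holds, then fails, then holds again.

Define $m^*(H)=\max\big\{m(H),\ \max_{F\subseteq H}\frac{e(F)-1}{v(F)-1}\big\}$. Note that $m^*(H)<\zeta$.

**Corollary 3.** (a) For every connected $H$ and $\varepsilon>0$, the LCLT holds in $G(n,p)$ for $n^{-1/m^*(H)+\varepsilon}\le p\le1/2$. It holds in the RCM for $n^{-1/m^*(H)+\varepsilon}\le p\le n^{-\varepsilon}$.

(b) If $H$ is a tree, or is connected and vertex- or edge-transitive, the LCLT holds in $G(n,p)$ for all $n^{-1/m(H)}\ll p\le1/2$.

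For example, let $H$ be $K_4$ with a pendant edge and $p=n^{-\alpha}$. The central limit theorem holds exactly for $\alpha<2/3$, but the LCLT holds exactly for $\alpha<3/5=1/m^*(H)$. For graphs outside the class in Theorem 2(b), I do not determine whether every gap destroys the LCLT.

The main work is the following Fourier estimate. Put $\Psi_F^*=\min_{F\subseteq F'\subseteq H}\Psi_{F'}$.

**Theorem 4.** Take exactly $n$ independent uniform points, joined with probabilities $pW(x,y)$; the case $W\equiv1$ is $G(n,p)$. Fix $0<\varepsilon\le1$ and $B>0$, and suppose $\Phi\ge n^\varepsilon$. Let $F\subseteq H$ be connected, let $|t|\le\pi$, and put $s=|t|\Psi_H$. Suppose that
$$s\ge n^\varepsilon\Psi_F^{1/2},\qquad\text{and either}\quad s\le n^{-\varepsilon}\Psi_F^*\quad\text{or}\quad F=H.$$
Then $|\mathbb Ee^{itX}|=O(n^{-B})$, uniformly in $p$ and $t$.

We use decoupling and Taylor expansion as in [Be, SS], and we first expose a larger random graph, as in [CHZ]. We also use Janson's centred counts [Ja] and the polynomial relations between disconnected and connected counts (see [SSZ]).

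The new ingredient is an induction over polynomial phases. Either a largest term of the phase forces decay, or all largest terms can be removed. A nondegeneracy condition, which we call activity, survives each removal, so decay must eventually occur.

## 2. Tools

Constants may depend on all fixed parameters, and $n$ is large. "W.o.p." means with probability $1-O(n^{-B})$ for every $B$. Write $\langle y\rangle$ for the distance from $y$ to $2\pi\mathbb Z$.

We use McDiarmid's bounded differences inequality. We also use hypercontractivity [OD]: a polynomial $R$ of degree $k$ in independent uniform bits satisfies $\|R\|_\ell\le(\ell-1)^{k/2}\|R\|_2$ for $\ell\ge2$.

### Patterns

Let $[n]$ be partitioned into $J$ colour classes, each of size between $\nu/2$ and $2\nu$, where $\nu=n/J\ge1$. Let $U\subseteq[n]$.

A *$U$-pattern* $D$ is a graph with at most $h$ vertices, between $1$ and $d$ edges, and no isolated vertices. Each vertex is either *pinned* (it is an element of $U$) or *free* (it carries a colour). No edge joins two pinned vertices. Patterns are taken up to isomorphisms that fix pins and preserve colours.

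A *copy* of $D$ is an edge set obtained by placing the free vertices at distinct vertices of $[n]\setminus U$ of the right colours. Let $v(D)$ count the free vertices. The *size* of $D$ is $v(D)+e(D)$. Put
$$\Lambda_D=\nu^{v(D)}p^{e(D)}.$$
A *subpattern* is spanned by a nonempty set of edges. Call $D$ *$L$-rich* if $\Lambda_{D'}\ge L$ for every subpattern $D'$.

**Lemma 5.** Let $I_e$ be independent indicators with means $p_e\le2p$. Let $D$ be $L$-rich with $L\ge1$, and let $|g|\le1$. For even $\ell$, with sums over copies $S$ of $D$,
$$\Big\|\sum_Sg(S)\prod_{e\in S}(I_e-p_e)\Big\|_\ell\le C\ell^h\Lambda_D^{1/2},$$
$$\Big\|\sum_Sg(S)\Big(\prod_{e\in S}I_e-\prod_{e\in S}p_e\Big)\Big\|_\ell\le C\ell^h\Lambda_DL^{-1/2}.$$
Consequently these sums exceed $y\Lambda_D^{1/2}$ and $y\Lambda_DL^{-1/2}$ in absolute value, respectively, with probability $O(\exp(-cy^{1/h}))$.

*Proof.* Expand the $\ell$th power of the first sum. Only $\ell$-tuples of copies that cover each of their edges at least twice contribute. There are at most $(\ell h)^{\ell h}$ overlap types. A type whose union has $v$ free vertices and $e$ edges contributes at most $C^\ell\nu^vp^e$.

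Give each free vertex the weight $\log\nu$ and each edge the weight $\log p$. Let $m(z)\ge2$ be the multiplicity of a free vertex or edge $z$. Then
$$\tfrac\ell2\log\Lambda_D-\log(\nu^vp^e)=\sum_{i=1}^\ell\int_0^{1/2}\operatorname{weight}\Big\{z\in\text{copy }i:\ \tfrac12-\tfrac1{m(z)}>\tau\Big\}\,d\tau.$$
Each set on the right contains the free endpoints of its edges, so it has nonnegative weight by richness. Hence $\nu^vp^e\le\Lambda_D^{\ell/2}$, which proves the first bound.

For the second, substitute $I_e=(I_e-p_e)+p_e$. Apply the first bound to each subpattern $D'$, whose coefficients are $O(\Lambda_D/\Lambda_{D'})$. Markov's inequality gives the tails. ∎

**Lemma 6.** Let edges on $[n]$ be independent, with probabilities at most $2p$. Fix $\eta>0$ and $F\subseteq H$, allowing isolated vertices here and in the definition of $\Psi_F^*$. W.o.p., every injection $V(F)\to[n]$ has at most $n^\eta\Psi_H/\Psi_F^*$ injective extensions to $V(H)$ under which all edges of $E(H)\setminus E(F)$ are present.

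*Proof.* Expand the $\ell$th moment, adding extensions one at a time. Each new extension meets $F$ and its predecessors in some $F'\supseteq F$, and contributes a factor $O_\ell(\Psi_H/\Psi_{F'})$. Apply Markov's inequality with $\ell$ large, and a union bound. ∎

### Three analytic lemmas

**Lemma 7.** Let $M\ge n^c$. Let $f,R$ be real functions of $O(n^2)$ independent uniform bits, with $\deg R\le h^2$ and $\|R\|_2\le M^{-1/4}$. Suppose that, whenever at most $M^{1/2}$ bits are fixed, the conditional mean of $e^{if}$ has modulus at most $e^{-cM}$. Then
$$|\mathbb Ee^{i(f+R)}|\le\exp(-M^{1/(5h^2)}).$$

*Proof.* Let $\ell$ be the largest even integer not exceeding $M^{1/(4h^2)}$. Replace $e^{iR}$ by its Taylor polynomial of degree $\ell-1$. By hypercontractivity the error is at most $\mathbb E|R|^\ell\le M^{-\ell/8}$.

The Taylor polynomial is a combination of Walsh characters, each involving at most $h^2\ell\le M^{1/2}$ bits. The absolute values of its coefficients sum to at most $n^{O(\ell)}$. It therefore contributes at most $n^{O(\ell)}e^{-cM}$. ∎

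**Lemma 8.** Let $\beta$ be real and $T\ge\max(1,|\beta|)$. There is a complex measure $\lambda$ on $[-5T,5T]^2$, of total variation $O(T^2)$, such that
$$e^{i\beta y_1y_2}=\int e^{i(u_1y_1+u_2y_2)}\,d\lambda(u)+O(e^{-T/2})\qquad(|y_1|,|y_2|\le1).$$

*Proof.* Let $\chi$ be $1_{[-2,2]}$ convolved with the centred Gaussian of variance $1/T$. Then $|1-\chi|\le2e^{-T/2}$ on $[-1,1]$, and $|\chi(y\pm i)|\le e^{T/2}\chi(y)$ for real $y$.

The entire function $f=\chi(y_1)\chi(y_2)e^{i\beta y_1y_2}$ satisfies $|\hat f|\le16$. Shifting one contour by $\pm i$ gives $|\hat f(u)|\le Ce^{3T-\max(|u_1|,|u_2|)}$. Truncate the Fourier inversion formula to $[-5T,5T]^2$. ∎

**Lemma 9.** Let $a$ be a real polynomial of bounded degree on a cube of bounded dimension. Put $b(a)=\min\{1,\min_{m\in\mathbb Z}\|a-2\pi m\|_\infty\}$. Then $\langle a\rangle\le\pi b(a)$ everywhere, and the average of $\langle a\rangle^2$ is at least $c\,b(a)^2$.

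*Proof.* The first claim is clear. Rescale to the unit cube and subtract a multiple of $2\pi$ so that $|a(0)|\le\pi$. If $\|a\|_\infty\le\pi$, use equivalence of norms.

If $\|a\|_\infty$ exceeds a large constant, use the van der Corput bound $|\int e^{ia}|\le C\|a-a(0)\|_\infty^{-1/\deg a}$ from [SW]. It gives $\int\langle a\rangle^2\ge2\int(1-\cos a)\ge1$.

The remaining polynomials lie in a compact set on which $\int\langle a\rangle^2$ is continuous and positive. ∎

## 3. Proof of Theorem 4

### 3.1 Setup

Put
$$\theta=n^{-\varepsilon/8},\qquad\delta_0=\frac{\varepsilon}{10h},\qquad\delta_k=\frac{\delta_{k-1}}{1000h^3}.$$
Divide the cube into $J$ equal cubical cells, where $J\le n^{\delta_{h+d}}$ is of that order. On each product of two cells, replace $W$ by its Taylor polynomial at the centre, of large fixed degree, lowered by the uniform error bound. This changes the law of the graph by $O(n^{-B})$ in total variation. So we may assume that $W$ is symmetric, piecewise polynomial of bounded degree, and satisfies $c\le W\le1$.

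Colour each vertex by its cell and condition on the colours. W.o.p. all classes have size between $\nu/2$ and $2\nu$. The positions $x_i$ remain independent and uniform in their cells. (For $G(n,p)$, one may take $J=1$ and all coefficients below constant.)

For $e=ij$ let $p_e=pW(x_i,x_j)$. Sample a graph $\Gamma$ with edge probabilities $2p_e$. Then keep each $e\in\Gamma$ according to an independent uniform bit $\xi_e\in\{0,1\}$. Set $\xi_e=0$ for $e\notin\Gamma$, and $\xi^S=\prod_{e\in S}\xi_e$. The positions and $\Gamma$ form the *environment*. In this section, $\mathbb E_\xi$ and $\|\cdot\|_2$ refer to the bits, with the environment fixed.

A *coefficient* for a pattern $D$ is a real polynomial $a$ in the positions of its free vertices, invariant under $\operatorname{Aut}D$. Its norm $\|a\|$ is the supremum over the corresponding product of cells. Summing over all copies of $D$, define
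$$X_D[a]=\sum_Sa(x_S)\xi^S,\qquad\gamma_D[a]=\sum_Sa(x_S)\prod_{e\in S}(\xi_e-p_e).$$
Let $N_D$ be the number of copies of $D$ in $\Gamma$.

A *$U$-phase* is an expression $P=\text{const}+\sum_DX_D[a_D]$, summed over $U$-patterns. Its size is the largest size of a pattern with $a_D\ne0$. Call $D$ *main* if it has no pins and, ignoring colours, is isomorphic to a subgraph of $H$. The *weight* and *minor weight* of $P$ are
$$w(P)=\sum_D\|a_D\|N_D,\qquad w'(P)=\sum_{D\text{ not main}}\|a_D\|N_D.$$

Let $\Delta_ef=f|_{\xi_e=1}-f|_{\xi_e=0}$ and $\Delta_S=\prod_{e\in S}\Delta_e$. The *activity* of $f$ is
$$\mathcal A(f)=\sum_{S\text{ a copy of }F\text{ in }\Gamma}\mathbb E_\xi\langle\Delta_Sf\rangle.$$
It is subadditive, and unchanged by adding a constant or a $2\pi\mathbb Z$-valued function. By Lemma 5, w.o.p. $\Gamma$ has $\Theta(\Psi_F)$ copies of $F$ and $\Theta(\Psi_H)$ copies of $H$. On this event, polynomials of degree at most $d$ satisfy
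$$\mathcal A\Big(\sum_{T\subseteq\Gamma}c_T\xi^T\Big)\le C\sum_{T\ne\emptyset}|c_T|,\qquad\mathcal A(R)\le C\Psi_F^{1/2}\|R\|_2.\tag{1}$$
The first bound holds because each $T$ contains $O(1)$ sets $S$. The second follows from Cauchy–Schwarz, since the Walsh expansion gives $\sum_S\|\Delta_SR\|_2^2\le C\|R\|_2^2$.

**Proposition 10.** Assume the hypotheses of Theorem 4. Fix $0\le k\le h+d$ and constants $\kappa,q$. W.o.p. the environment has the following property. Let $|U|\le n^{\delta_k}$, and let $P$ be a $U$-phase of size at most $k$, with coefficients of degree at most $q$, such that
$$w(P)\le\kappa s,\qquad w'(P)\le\kappa\theta s,\qquad\mathcal A(P)\ge s/\kappa.\tag{2}$$
Let $R$ be a real polynomial in $\xi$ of degree at most $d$, with $\|R\|_2\le n^{\delta_k}$. Then
$$|\mathbb E_\xi e^{i(P+R)}|\le\exp(-n^{\delta_k}).$$

Here $U$, $P$ and $R$ may depend on the environment.

*Deduction of Theorem 4.* Replace $F$ by a supergraph attaining $\Psi_F^*$. This supergraph is connected because $\Phi>1$, and the hypotheses persist. So assume $\Psi_F=\Psi_F^*$.

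Take $U=\emptyset$, $P=tX$, $R=0$ and $k=h+d$. Then $w(P)\asymp s$ and $w'(P)=0$. It remains to show $\mathcal A(P)\ge cs$. If $F=H$, this is immediate from $\Delta_SX=1$.

Otherwise, let $g(S)$ count the copies of $H$ in $\Gamma$ that contain $S$. Let $g_0(S)$ count those in which $S$ is the image of the specified subgraph $F\subseteq H$. Both $\sum_Sg(S)$ and $\sum_Sg_0(S)$ are $\Theta(\Psi_H)$. Hence at most $Cs\le Cn^{-\varepsilon}\Psi_F$ sets $S$ have $|t|g(S)>\pi$.

By Lemma 6, $g_0\le n^{\varepsilon/2}\Psi_H/\Psi_F$ w.o.p., so these sets contribute $o(\Psi_H)$ to $\sum_S g_0(S)$. Every other $S$ satisfies
$$\mathbb E_\xi\langle t\Delta_SX\rangle=|t|\,\mathbb E_\xi\Delta_SX\ge2^{-d}|t|g_0(S).$$
Thus $\mathcal A(P)\ge cs$. ∎

We prove Proposition 10 by induction on $k$. For $k=0$ the phase is constant, so (2) is impossible. For $k\ge1$ put
$$\delta=\delta_k,\qquad L=n^{\delta_{k-1}/6},\qquad M=\lfloor L^{1/(20h)}\rfloor.$$
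Note that $L\le n^{\varepsilon/120}$. For each $U$ there are $O(n^{h\delta})$ patterns. From now on *rich* means $L$-rich. Main patterns are $n^{0.9\varepsilon}$-rich, because $J^h\le n^{\varepsilon/10}$.

### 3.2 Typical environments

For each $U$ and $D$, fix $M^2$ *blocks*, in a way that depends only on $U$, $D$ and the colours. Block $j$ assigns to each free vertex $u$ of $D$ a set $V_{j,u}$ of $\lfloor\nu/(4hM^2)\rfloor$ vertices outside $U$, of the colour of $u$. All these sets are disjoint. A copy is *aligned* with block $j$ if it places each $u$ in $V_{j,u}$.

W.o.p. the following hold for all $|U|\le n^\delta$, all $U$-patterns $D$, and all coefficients $a$ of degree at most $q$.

* **(T1)** If $D$ is rich, then $N_D\asymp\Lambda_D$ and $\|\gamma_D[a]\|_2\le\|a\|(L\Lambda_D)^{1/2}$.
* **(T2)** If $D$ is not rich, some set of $O(L)$ vertices outside $U$ meets every copy of $D$ in $\Gamma$.
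* **(T3)** If $D$ is main, each vertex lies in at most $n^{-\varepsilon/3}\Lambda_D$ copies of $D$ in $\Gamma$.
* **(T4)** If $D$ is rich, $\|a\|\le n^{h+1}$ and $b(a)^2\Lambda_D\ge L$, then each block satisfies $\sum_S\langle a(x_S)\rangle^2\ge1$, summed over its aligned copies in $\Gamma$.

There are $\exp(O(n^\delta\log n))$ choices of $U$ and $D$. It suffices to show that each statement fails with probability $O(\exp(-cL^{1/(6h)}))$ for a fixed choice.

For (T1), apply Lemma 5 to $N_D$, and to $\gamma_D[a]$ with $a$ in a fixed basis, in coordinates rescaled to the cells. By Jensen's inequality, the moments of the conditional norm $\|\gamma_D[a]\|_2$ are bounded by the unconditional moments of $\gamma_D[a]$.

For (T2), take a subpattern $D'$ with $\Lambda_{D'}<L$. The probability that $\Gamma$ contains $m$ copies of $D'$ with disjoint free vertex sets is at most $(CL)^m/m!$. This is at most $e^{-L}$ for some $m=O(L)$. Use the free vertices of a maximal such family.

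For (T3), the count has mean $O(\Lambda_D/\nu)$. Apply Lemma 5 with richness $n^{0.9\varepsilon}$ and $y=n^{0.1\varepsilon}$.

For (T4), first fix $a$, and put $g=\langle a\rangle^2/(\pi b(a))^2\in[0,1]$. By Lemma 9 and McDiarmid's inequality in the positions, the average of $g$ over all aligned copies is at least a positive constant, except with probability $\exp(-c\nu/M^2)$.

Given such positions, the sum of $g$ over aligned copies in $\Gamma$ has mean at least $c\Lambda_DM^{-2h}\ge c\Lambda_DL^{-1/10}$. Lemma 5 with $y=L^{1/6}$ bounds its deviation by $\Lambda_DL^{-1/3}$. Hence $\sum_S\langle a(x_S)\rangle^2\ge cL^{9/10}$. Finally, take a union bound over the blocks and over an $n^{-h-1}$-net of the allowed coefficients, which has size $n^{O(1)}$.

Now fix such an environment, and $U,P,R$ as in the proposition. For rich $D$, (2) gives $\|a_D\|\le\kappa s\le n^{h+1}$. Call a pattern *connected* if its free vertices induce a connected graph.

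### 3.3 Case 1: a largest term forces decay

Suppose some rich connected $D$ of size $k$ has $b(a_D)^2\Lambda_D\ge L$. Let $c_S\in[-\pi,\pi]$ be congruent to $a_D(x_S)$ modulo $2\pi$. The edges of aligned copies fall into $e(D)$ disjoint *classes*, one for each edge of $D$. Different blocks use disjoint edges.

**Pruning.** Let $c_0$ be a small constant. In each block, start with all aligned copies in $\Gamma$, and give $S$ the mass $c_S^2$. The total mass is at least $1$ by (T4).

While the total exceeds $c_0$ and at least two copies survive, choose a class in which the survivors use at least two edges. Among these edges, delete the one carrying the least mass, together with the copies through it. Each step removes at most half the mass. We end either with total mass in $[c_0/2,c_0]$, or with a single copy of mass at least $c_0/2$.

Let $\xi'$ be an independent copy of $\xi$, and put
$$Z_j=\sum_{S\text{ surviving in block }j}c_S\prod_{e\in S}(\xi_e-\xi'_e).$$
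This variable is symmetric, and
$$0\le\mathbb E\cos Z_j\le1-c.\tag{3}$$
Indeed, for a single copy the mean is $1-2^{-e(D)}(1-\cos c_S)$. Otherwise $\mathbb EZ_j^2=2^{-e(D)}\sum c_S^2$, and hypercontractivity gives $\mathbb EZ_j^4\le9^d(\mathbb EZ_j^2)^2$. Taylor's formula then gives (3) for small $c_0$.

**Making the remainder small.** Divide the blocks into $M$ groups of $M$. For a group, let $R'$ be the sum of the Walsh terms of $R$ that involve an edge of one of its surviving copies. Each term is counted by at most $d$ groups. So some group has
$$\|R'\|_2^2\le dn^{2\delta}/M\le M^{-1/2}.$$
Call the edges of that group's surviving copies *live*. Put $f=P+R-R'$, and note that $R-R'$ does not depend on live bits.

**Decoupling.** Fix any $M^{1/2}$ bits. Fix also all bits that are not live, and all live bits of any block containing one of the original fixed bits. At least $M/2$ blocks remain.

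Let $Y_1,\dots,Y_{e(D)}$ be the vectors of remaining bits in the classes, and let $Y_i^0,Y_i^1$ be independent copies of $Y_i$. Repeated Cauchy–Schwarz gives
$$|\mathbb Ee^{if}|^{2^{e(D)}}\le\mathbb E\exp\Big(i\sum_{\omega\in\{0,1\}^{e(D)}}(-1)^{|\omega|}f\big(Y_1^{\omega_1},\dots,Y_{e(D)}^{\omega_{e(D)}}\big)\Big).$$

A monomial $\xi^S$ of $P$ cancels in the alternating sum unless $S$ has an unfixed edge in every class. Such an $S$ has at least $e(D)$ edges, and has a vertex in each of the $v(D)$ disjoint sets $\bigcup_jV_{j,u}$. Since $P$ has size at most $k$, the set $S$ has exactly one edge per class and exactly one vertex in each of these sets. Since $D$ is connected, $S$ is a surviving copy in a single block.

The alternating sum therefore equals $\sum_jZ_j$ modulo $2\pi$, summed over the remaining blocks. The $Z_j$ are independent, so (3) gives $|\mathbb Ee^{if}|\le e^{-cM}$. Lemma 7 yields
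$$|\mathbb E_\xi e^{i(P+R)}|\le\exp(-M^{1/(5h^2)})\le\exp(-n^\delta).$$

### 3.4 Case 2: all largest terms can be removed

Suppose Case 1 does not occur. We remove the patterns of size $k$ in three steps. Each step keeps the degrees of coefficients bounded, and has the following effect:

> **(∗)** The weight remains $O(s)$, the minor weight remains $O(\theta s)$, and the activity changes by $O(\theta s)$.

**Step 1: rich connected patterns.** For such a $D$ of size $k$, write $a_D=2\pi m+a$ with $m\in\mathbb Z$, $\|a\|\le\|a_D\|$ and $\|a\|^2\Lambda_D<L$. Replace $X_D[a_D]$ in $P$ by $X_D[a]-\gamma_D[a]$, and add $\gamma_D[a]$ to $R$. This does not change $e^{i(P+R)}$.

Expanding the products gives
$$X_D[a]-\gamma_D[a]=\text{const}+\sum_{D'\subsetneq D}X_{D'}[a'_{D'}],\qquad\|a'_{D'}\|\le C\|a\|\Lambda_D/\Lambda_{D'}.$$
To see this, note that the coefficient of $\xi^{S'}$ is $\pm\sum_{S\supset S'}a(x_S)\prod_{e\in S\setminus S'}p_e$. Inclusion–exclusion over coincidences of vertices expresses this as a polynomial in $x_{S'}$ that depends only on the pattern of $S'$ and on the environment. Counting terms gives the norm bound.

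By (T1), the new terms have weight $O(\|a_D\|N_D)$. They are main if $D$ is main. Also $\|\gamma_D[a]\|_2\le L$. By (1), the total change in activity is $O(n^{h\delta}L\Psi_F^{1/2})=O(\theta s)$. So (∗) holds, and the new remainder $R_1$ has $\|R_1\|_2\le L^2$.

**Step 2: rich disconnected patterns.** Split such a $D$ of size $k$ into two subpatterns $D_1,D_2$ with disjoint free vertex sets. Then $\Lambda_D=\Lambda_{D_1}\Lambda_{D_2}$. Put $\theta_D=\theta$ if $D$ is main, and let $\theta_D$ be a large constant otherwise. By (2) and (T1), summing over these patterns,
$$\sum_D\theta_D\|a_D\|\Lambda_D=O(\theta s).\tag{4}$$
By (T1) and (T3),
$$\#\{\text{pairs of copies of }D_1,D_2\text{ in }\Gamma\text{ sharing a vertex}\}=O(\theta_D\Lambda_D).\tag{5}$$

Expand $a_D$ in rescaled monomials and average over $\operatorname{Aut}D_1\times\operatorname{Aut}D_2$. This writes $X_D[a_D]$ as a bounded sum of products
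$$\beta X_{D_1}[f_1]X_{D_2}[f_2],\qquad\|f_i\|\le1,\quad|\beta|\le C\|a_D\|,$$
minus the contribution of pairs of copies that share a free vertex. That contribution is a $U$-phase of size less than $k$. By (5), its weight is $O(\theta_D\|a_D\|\Lambda_D)$.

Put $z_i=X_{D_i}[f_i]-\mathbb E_\xi X_{D_i}[f_i]$. Each product equals $\beta z_1z_2$, plus a constant, plus multiples of the $X_{D_i}[f_i]$. These multiples have weight $O(\|a_D\|\Lambda_D)$, and are main if $D$ is main. It remains to remove $\beta z_1z_2$.

Let $y_i=z_i/(\theta_D\Lambda_{D_i})$. We claim that
$$\mathbb P_\xi(|y_i|>1)\le e^{-L},\qquad\mathcal A(\beta z_1z_2)=O(\theta_D\|a_D\|\Lambda_D).\tag{6}$$
If $D$ is not main, then $|y_i|\le1$ always, and the second bound follows from (1).

Suppose $D$ is main. By (T3), the squared effects of the individual bits on $z_i$ sum to $O(n^{-\varepsilon/3}\Lambda_{D_i}^2)$. McDiarmid's inequality gives the first bound, and also $\mathbb E_\xi|z_i|\le\theta\Lambda_{D_i}$.

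For a copy $S$ of $F$, write $z_i=\sum_{I\subseteq S}z_{i,I}\xi^I$, where $z_{i,I}$ does not depend on the bits in $S$. Then
$$\Delta_S(z_1z_2)=\sum_{I\cup I'=S}z_{1,I}z_{2,I'}.$$
For $I\neq\emptyset$, the quantity $|z_{i,I}|$ is at most the number of copies of $D_i$ in $\Gamma$ containing $I$. If $I$ and $I'$ are both nonempty, they share a vertex, **because $F$ is connected**. By (5), these terms sum over all $S$ to $O(\theta\Lambda_D)$ in absolute value. The terms with $I$ or $I'$ empty obey the same bound in expectation, since $\mathbb E_\xi|z_{i,\emptyset}|\le2^d\mathbb E_\xi|z_i|$. This proves (6).

Now apply Lemma 8 to $\beta z_1z_2=(\beta\theta_D^2\Lambda_D)y_1y_2$, with $T=|\beta|\theta_D^2\Lambda_D+L$. It replaces this product by a phase $u_1y_1+u_2y_2$ of size less than $k$ and weight
$$O(T/\theta_D)=O(\theta_D\|a_D\|\Lambda_D+L/\theta).$$
Since $s\ge n^\varepsilon$, we have $n^{h\delta}L/\theta\le\theta s$. Together with (1), (4) and (6), this proves (∗) for all values of the integration variables.

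We make all $O(n^{h\delta})$ replacements simultaneously. The product of the measures has total variation at most $\exp(O(n^{h\delta}\log n))\le e^{\sqrt L}$. By Lemma 8 and (6),
$$|\mathbb E_\xi e^{i(P+R)}|\le e^{-cL}+e^{\sqrt L}\sup_{P_1}|\mathbb E_\xi e^{i(P_1+R_1)}|.\tag{7}$$
Here $P_1$ ranges over the resulting $U$-phases. None of them contains a rich pattern of size $k$.

**Step 3: patterns that are not rich.** Add to $U$ the sets supplied by (T2) for all remaining patterns of size $k$. This gives a set $U'$ with $|U'|\le L^2$. Let $E$ be the set of edges of $\Gamma$ inside $U'$, so that $|E|\le L^4$.

For $\omega\in\{0,1\}^E$, let $P_\omega$ be $P_1$ with $\xi_E$ set to $\omega$. Regard the vertices of $U'$ as pinned, and discard patterns with no copies in $\Gamma$. Then $P_\omega$ is a $U'$-phase with $w(P_\omega)\le w(P_1)$. Its size is less than $k$, because every copy of size $k$ has lost a free vertex.

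Main monomials that avoid $U'$ are unchanged. By (T3), all other monomials of $P_1$ have total weight at most
$$w'(P_1)+CL^2n^{-\varepsilon/3}w(P_1)=O(\theta s).$$
With (1), this proves (∗).

Finally,
$$e^{iP_1}=\sum_\omega e^{iP_\omega}\prod_{e\in E}\frac{1+e^{i\pi(\xi_e-\omega_e)}}2.$$
Each product is an average of functions $e^{iR_2}$, where $R_2$ has degree at most one and $|R_2|\le\pi L^4$. Thus $\|R_1+R_2\|_2\le L^6=n^{\delta_{k-1}}$.

By (∗), each $P_\omega$ satisfies (2) with a larger constant $\kappa'$, and has coefficients of degree at most a constant $q'$. The induction hypothesis for $(k-1,\kappa',q')$ and (7) give
$$|\mathbb E_\xi e^{i(P+R)}|\le e^{-cL}+e^{\sqrt L}\,2^{L^4}e^{-L^6}\le\exp(-n^\delta).$$
This proves Proposition 10 and Theorem 4. ∎

## 4. Proof of Theorem 1

Let $\Phi_0=\Phi$ in $G(n,p)$, and $\Phi_0=\min(\Phi,n)$ in the RCM. Summing over overlaps of two copies gives $\sigma^2\asymp\Psi_H^2/\Phi_0$; see [JŁR, Lemma 3.5] and [LP1, Proposition 5.1].

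**Low frequencies.** We use the following consequence of [BKR, Theorem 1]. Consider a sum of centred variables $Y_a$ with a dependency graph and with variance $\sigma^2$. The bounded-Lipschitz distance of the standardised sum from the standard normal law is at most
$$C\sigma^{-3}\sum\big(\mathbb E|Y_aY_b Y_c|+\mathbb E|Y_aY_b|\,\mathbb E|Y_c|\big).$$
The sum runs over triples that are connected in the dependency graph, with repetitions allowed.

Apply this to the centred indicators of copies of $H$. In $G(n,p)$, two copies are adjacent if they share an edge. For the RCM, take $N$ potential vertices, each present with probability $n/N$, call copies adjacent if they share a vertex, and let $N\to\infty$.

In both cases each summand is at most a constant times the probability that all three copies are present. Adding the copies one at a time bounds the sum by $O(\Psi_H^3/\Phi_0^2)$. Therefore
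$$\big|\mathbb Ee^{iu(X-\mu)/\sigma}-e^{-u^2/2}\big|\le C(1+|u|)\Phi_0^{-1/2}.\tag{8}$$

**The remaining frequencies.** Fix $\eta>0$. We claim that, for every $B$,
$$|\mathbb Ee^{itX}|=O(n^{-B})\qquad(n^\eta/\sigma\le|t|\le\pi).\tag{9}$$
In this range $s=|t|\Psi_H\ge cn^\eta\Phi_0^{1/2}$.

As there is no gap, the open intervals $(\psi_j/2,\psi_j)$ for $j<r$, together with $(\psi_r/2,\infty)$, cover $(\psi_1/2,\infty)$. For closed $F$, both $\Psi_F$ and $\Psi_F^*$ equal $n^{\psi(F)+o(1)}$. By compactness, Theorem 4 applies with a single $\varepsilon$ whenever $\log_ns$ lies in a given compact subset of $(\psi_1/2,\infty)$.

This proves (9) in $G(n,p)$. The same frequencies are covered in the RCM, by conditioning on the number of vertices, which lies in $[n/2,2n]$ w.o.p. This proves (9) in the RCM when $\psi_1\le1$.

Suppose now that $\psi_1>1$ in the RCM. Since $\psi_1\le2-\alpha<2$, it suffices to treat $n^{1/2+\varepsilon}\le s\le n^{1-\varepsilon}$ for fixed $\varepsilon>0$. Sample the RCM $\Gamma$ of intensity $2n$, and keep each vertex $v$ according to an independent uniform sign $\chi_v$. Let $\tau>0$ be small.

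Apply Lemma 5 with one colour and $U=\{v\}$, using $\Phi/n\ge n^c$. W.o.p. every vertex lies in $\Theta(\Psi_H/n)$ copies of $H$ in $\Gamma$. By Lemma 6, w.o.p. every pair of vertices lies in at most $n^\tau\Psi_H/\Phi$ copies.

Given $\Gamma$, expand $tX$ in the signs $\chi_v$. Its linear coefficients have modulus $\Theta(s/n)=o(1)$. The squares of its coefficients of degree at least two sum to $O(n^\tau s^2/\Phi)$.

Choose a set $T$ of $\lceil n^{2+\tau}/s^2\rceil$ vertices, and let $R$ consist of the terms of degree at least two that meet $T$. By averaging, $T$ can be chosen so that
$$\|R\|_2^2\le Cn^{1+2\tau}/\Phi\le n^{-\tau/2}.$$
The function $f=tX-R$ is linear in the signs in $T$. After any $n^{\tau/2}$ signs are fixed, the remaining signs in $T$ give
$$|\mathbb Ee^{if}|\le\exp(-c|T|s^2/n^2)\le\exp(-cn^\tau).$$
Lemma 7 with $M=n^\tau$ completes the proof of (9).

**Inversion.** By Fourier inversion, (8) and (9),
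$$\mathrm{Err}\le\int_{|u|\le\pi\sigma}\big|\mathbb Ee^{iu(X-\mu)/\sigma}-e^{-u^2/2}\big|\,du+\int_{|u|>\pi\sigma}e^{-u^2/2}\,du=O(n^{2\eta}\Phi_0^{-1/2}).$$
Since $\eta$ is arbitrary, Theorem 1 follows. ∎

## 5. Failure of the LCLT, and consequences

**Proposition 11.** In $G(n,p)$, let $p\le1/2$ and $\Phi\to\infty$. Suppose $K\subsetneq H$ satisfies $\Psi_F\ge c\Psi_K^2$ for every $F\subseteq H$ with $F\not\subseteq K$. Then the LCLT fails.

*Proof.* Let $Y_F$ count the embeddings of $F$ in $G(n,p)$. Let $\tilde\gamma_F$ be the same sum over injections, with each edge indicator $I_e$ replaced by $I_e-p$. Then $\|\tilde\gamma_F\|_2\asymp\Psi_F^{1/2}$. With $(x)_j$ the falling factorial,
$$Y_H=\sum_Fp^{d-e(F)}(n-v(F))_{h-v(F)}\,\tilde\gamma_F,$$
where $F$ runs over all edge subsets of $H$, including the empty one.

Put $\lambda=p^{d-e(K)}(n-v(K))_{h-v(K)}\asymp\Psi_H/\Psi_K$. The terms with $F\subseteq K$ sum exactly to $\lambda Y_K$. Hence
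$$Y_H/\lambda=Y_K+\rho,\qquad\rho=\sum_{F\not\subseteq K}c_F\,\tilde\gamma_F/\Psi_F^{1/2},\qquad c_F\asymp\Psi_K/\Psi_F^{1/2}=O(1).$$
If $F$ is disconnected, then $c_F\to0$. Indeed, one component is not contained in $K$, and the others contribute a factor of at least $\Phi$ to $\Psi_F$.

By Janson's theorem ([Ja]; see also [JŁR, Chapter 6]), when $\Phi\to\infty$ and $p$ converges, the variables $\tilde\gamma_F/\Psi_F^{1/2}$ for connected $F\subseteq H$ converge jointly to a centred Gaussian vector. So along a subsequence, $\rho$ converges in law to $N(0,v)$ for some finite $v\ge0$.

Take $t=2\pi|\operatorname{Aut}H|/\lambda$. Since $Y_K$ is an integer,
$$\mathbb Ee^{itX}=\mathbb Ee^{2\pi i\rho}\to e^{-2\pi^2v}>0.$$

On the other hand, $\Psi_H\ge c\Psi_K^2$ gives $t\to0$, and $t\sigma\asymp\Psi_K/\Phi^{1/2}\to\infty$. The LCLT would imply, by Scheffé's argument, that the law of $X$ is within $o(1)$ in $\ell^1$ of the discretised normal density. By summation by parts, the Fourier transform of that density at $t$ is $O(1/(t\sigma))=o(1)$. This is a contradiction. ∎

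For example, let $H$ be $K_4$ with a pendant edge, $K=K_4$, and $3/5\le\alpha<2/3$. Every $F\not\subseteq K$ has $\psi(F)\ge\psi(K)+1-\alpha\ge2\psi(K)$. So the LCLT fails at $p=n^{-\alpha}$.

**Lemma 12.** Suppose $\psi_{j+1}\ge2\psi_j$. Let $K^1,\dots,K^\ell$ be the maximal members of the family of closed connected subgraphs with $\psi\le\psi_j$. Then:

1. Every connected $F$ with $\psi(F)<\psi_{j+1}$ lies in some $K^i$.
2. We have $\psi_j\le1-\alpha$. Each $K^i$ is a proper induced subgraph with more edges than vertices.
3. The $K^i$ are pairwise vertex-disjoint and non-adjacent.

*Proof.* (1) A minimiser of $\psi$ among the supergraphs of $F$ is closed. It is connected because $\psi>0$. Its value is below $\psi_{j+1}$, hence at most $\psi_j$.

(2) Each $K^i$ is proper because $\psi(H)>\psi_j$. Add to $K^1$ a new edge of $H$ incident to it. By maximality the result lies in no $K^i$, so (1) gives $\psi_{j+1}\le\psi_j+1-\alpha$. Thus $0<\psi_j\le1-\alpha$.

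It follows that $\alpha<1$ and $v(K^i)-1\le\alpha(e(K^i)-1)$. This forces $\alpha>0$ and $e(K^i)>v(K^i)$. Closed subgraphs are induced when $\alpha>0$.

(3) Otherwise the union of two of them, with a joining edge if needed, is connected and has $\psi<2\psi_j$. This contradicts (1) and maximality. ∎

**Proof of Theorem 2.** (a) At $\alpha=1/m(H)$ the function $\psi$ is nonnegative, and
$$\psi(F\cup F')+\psi(F\cap F')=\psi(F)+\psi(F'),$$
where the intersection may have isolated vertices. So the union $K$ of all subgraphs with $\psi=0$ has $\psi(K)=0$. Since $H$ is unbalanced, $K\ne H$. Every $F\not\subseteq K$ has $\psi(F)>0=2\psi(K)$. The strict inequalities $\psi(F)>2\psi(K)$ persist for $\alpha$ near $1/m(H)$. Apply Proposition 11.

(b) If there is no gap, apply Theorem 1. If there is a gap, the hypothesis on $H$ forces $\ell=1$ in Lemma 12. Every $F\not\subseteq K^1$ has a component not contained in $K^1$. Hence $\psi(F)\ge\psi_{j+1}\ge2\psi(K^1)$, and Proposition 11 applies.

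(c) Let $K=K_5$, and let $Q$ be the square of the $17$-cycle. Form $H$ by joining $K$ and $Q$ with one edge. It has $22$ vertices and $45$ edges.

Put $g(F)=2v(F)-e(F)$, allowing isolated vertices. Both $K$ and $Q$ are $4$-regular and $4$-edge-connected. So a nonempty subgraph of either has $g=0$ if it is the whole graph, $g\ge1$ if it is proper, and $g\ge2$ if it misses a vertex.

Consequently $g(H)=-1$ and $g(F)\ge0$ for every proper subgraph $F$, so $H$ is strictly balanced. Moreover, if $F\not\subseteq K$ and $g(F)=0$, then $F$ contains $Q$ or is $H$ minus an edge. In both cases $e(F)\ge34$.

At $\alpha=43/90<22/45=1/m(H)$ we have $\psi(F)=g(F)/2+e(F)/45$. So $\psi(K)=2/9$, while $\psi(F)\ge1/2>2\psi(K)$ for all $F\not\subseteq K$. The LCLT fails by Proposition 11.

For $\alpha$ just below $22/45$, the only closed subgraph is $H$, so there is no gap. For small $\alpha$ there is no gap by Lemma 12(2). Theorem 1 gives the LCLT in both ranges. ∎

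**Proof of Corollary 3.** By passing to subsequences, we may assume $p=n^{-\alpha+o(1)}$.

(a) If $\alpha<1/m^*(H)$, then $\psi(F)>1-\alpha$ for every $F$. By Lemma 12(2) there is no gap, so Theorem 1 applies.

(b) First let $\alpha<1/m(H)$. For trees $m^*=m$, so (a) applies. Suppose a vertex- or edge-transitive $H$ had a gap. The union of the $K^i$ is invariant under $\operatorname{Aut}H$, so it contains every vertex. Lemma 12(3) and connectivity force $\ell=1$. Then $K^1$ is spanning and induced, which contradicts Lemma 12(2). So Theorem 1 applies.

Now let $\alpha=1/m(H)$. The graphs in question are trees, connected regular graphs, or connected biregular bipartite graphs, so they are strictly balanced. Hence $\mu=n^{o(1)}$ and $\mu\to\infty$, while $\Psi_F\ge n^c$ for proper subgraphs $F$. It follows that $\sigma^2/\mu=1+O(n^{-c'})$ for some $c'>0$.

The Stein–Chen bound for positively related indicators [JŁR, Chapter 6] gives
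$$d_{TV}(X,\operatorname{Poisson}(\mu))\le\sigma^2/\mu-1+2p^d=o(1/\sigma).$$
The local limit theorem for the Poisson distribution finishes the proof. ∎

## References

* [AM] P. Araújo, L. Mattos, Local central limit theorem for triangle counts in sparse random graphs, *Math. Proc. Cambridge Philos. Soc.* 180 (2026).
* [BKR] A. D. Barbour, M. Karoński, A. Ruciński, A central limit theorem for decomposable random variables with applications to random graphs, *J. Combin. Theory B* 47 (1989).
* [Be] R. Berkowitz, A local limit theorem for cliques in $G(n,p)$, arXiv:1811.03527.
* [CCCB] S. Chatterjee, A. Chatterjee, A. Chakraborty, B. B. Bhattacharya, Asymptotic normality of subgraph counts in sparse inhomogeneous random graphs, arXiv:2512.12937.
* [CHZ] A. Cohen Antonir, I. Hoshen, M. Zhukovskii, A local central limit theorem for clique counts in sparse random graphs, arXiv:2608.16882.
* [GK] J. Gilmer, S. Kopparty, A local central limit theorem for triangles in a random graph, *Random Structures Algorithms* 48 (2016).
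* [Ja] S. Janson, Orthogonal decompositions and functional limit theorems for random graph statistics, *Mem. Amer. Math. Soc.* 534 (1994).
* [JŁR] S. Janson, T. Łuczak, A. Ruciński, *Random Graphs*, Wiley, 2000.
* [LP1] Q. Liu, N. Privault, Normal approximation of subgraph counts in the random-connection model, arXiv:2301.12145.
* [LP2] Q. Liu, N. Privault, Normal to Poisson phase transition for subgraph counting in the random-connection model, arXiv:2409.16222.
* [OD] R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.
* [PP] M. D. Penrose, Y. Peres, Local central limit theorems in stochastic geometry, arXiv:1006.3523.
* [RR] A. Röllin, N. Ross, Local limit theorems via Landau–Kolmogorov inequalities, *Bernoulli* 21 (2015).
* [Ru] A. Ruciński, When are small subgraphs of a random graph normally distributed?, *Probab. Theory Related Fields* 78 (1988).
* [SS] A. Sah, M. Sawhney, Local limit theorems for subgraph counts, arXiv:2006.11369.
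* [SSZ] A. Sah, M. Sawhney, D. G. Zhu, Local limit theorem for joint subgraph counts, arXiv:2412.09535.
* [SW] E. M. Stein, S. Wainger, Oscillatory integrals related to Carleson's theorem, *Math. Res. Lett.* 8 (2001).
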